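\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{problem}[lem]{Problem}
\newtheorem*{thmL}{Global Lee-Yang-Fisher Theorem}
\newtheorem*{thmE}{Equidistribution Theorem}
\newtheorem*{thmV}{Volume Theorem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\EE}{\mathcal E}
\newcommand{\XX}{\mathcal X}
\newcommand{\MM}{\mathcal M}
\newcommand{\Zp}{\check{\mathsf Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Equidistribution to the Green current]{Equidistribution to the Green current for rational maps,\\ and Lee-Yang-Fisher zeros for all hierarchical lattices}
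\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bleher, Lyubich and Roeder obtained the limiting distribution of Lee-Yang-Fisher zeros for several hierarchical lattices from an equidistribution theorem for rational maps of $\CP^2$ that satisfy three hypotheses. We remove the hypotheses and find the exact exceptional set, in every dimension. A dominant algebraically stable map of $\CP^k$ of degree at least two has finitely many maximally superattracting periodic subvarieties. The normalized pullbacks of a closed positive $(1,1)$-current converge to the Green current if and only if its generic Lelong number vanishes along each of them. For hypersurfaces the convergence is exponentially fast. As a consequence, the Lee-Yang-Fisher zeros of every hierarchical lattice have a limiting distribution.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

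\section{Introduction}

\subsection{Lee-Yang-Fisher zeros}
Lee and Yang \cite{LY} related phase transitions of the Ising model to the zeros of its partition function in the complex magnetic field, and Fisher \cite{F} did the same for the complex temperature. When both parameters vary, the zeros form an algebraic curve. One asks whether these curves have a limiting distribution as the graph grows.

A \emph{generating graph} is a finite connected graph $\Gamma$ without loops, with $d\ge2$ edges, and with two marked vertices $a\ne b$ that are exchanged by an automorphism. Starting from a single edge $\Gamma_0$, substitute $\Gamma$ for every edge of $\Gamma_n$ to get $\Gamma_{n+1}$. Given spins $\pm$ on the vertices, assign the weights $1$, $zt$, $z^2$ to edges of type $++$, $+-$, $--$. Summing the product of the weights over all spin configurations on $\Gamma_n$ gives a polynomial $\Zp_n(z,t)$ of degree $2d^n$. This is the partition function of \cite{BLR} with denominators cleared. Its divisor $\mathcal S_n$ on $\CP^2$ is the locus of \emph{Lee-Yang-Fisher zeros}.

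Bleher, Lyubich and Roeder \cite{BLR} proved that $\mathcal S_n$ has a limiting distribution for the diamond and several other generating graphs. They left the tripod open, and asked whether the result is true for every $\Gamma$. It is.

\begin{thmL}
For every generating graph, the free energies $\frac1{2d^n}\log|\Zp_n|$ converge in $L^1_{\rm loc}(\C^2)$. The currents $\frac1{2d^n}[\mathcal S_n]$ converge on $\CP^2$ to a closed positive $(1,1)$-current, whose pluripotential is the limiting free energy. Both sequences converge exponentially fast.
\end{thmL}

\subsection{Equidistribution to the Green current}
Throughout, $f:\CP^k\dashrightarrow\CP^k$ is a dominant rational map of degree $d\ge2$ that is \emph{algebraically stable}, meaning that $\deg f^n=d^n$ for all $n$. We write $I(f)$ for its indeterminacy set and $S=\lim d^{-n}(f^n)^*\omega$ for its Green current \cite{Si}, where $\omega$ is the Fubini-Study form.

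Subvarieties are closed and irreducible. If a subvariety $Z$ lies in none of the sets $I(f^n)$, let $Z_n$ be the closure of $f^n(Z\setminus I(f^n))$. We call such a $Z\ne\CP^k$ \emph{regular periodic} if $Z_p=Z$ for some $p\ge1$. Let $\mathfrak m_Z$ be the maximal ideal of the local ring of $\CP^k$ at the generic point of $Z$, and put
\[
c_n(Z):=\max\{c:\ (f^n)^*\mathfrak m_{Z_n}\subset\mathfrak m_Z^{\,c}\},\qquad c_\infty(Z):=\lim_{n\to\infty}c_n(Z)^{1/n}.
\]
The limit exists and is at most $d$; see \S\ref{sec:super}. A regular periodic subvariety is \emph{maximally superattracting} if $c_\infty(Z)=d$. For points, this is the notion used in \cite{BLR}. Let $\EE$ be the family of all maximally superattracting subvarieties. For a current $\Theta$, let $\nu(\Theta,Z)$ be its generic, that is minimal, Lelong number on $Z$.

\begin{thmE}
The family $\EE$ is finite, and the following hold.
\begin{itemize}
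\item[(a)] A closed positive $(1,1)$-current $\Theta$ of mass one satisfies
\[
d^{-n}(f^n)^*\Theta\to S\quad\text{if and only if}\quad \nu(\Theta,Z)=0\ \text{ for every } Z\in\EE .
\]
When the condition fails, no subsequence converges to $S$.
\item[(b)] There is $\lambda\in(1,d)$, depending only on $f$, such that for every hypersurface $A$ containing no member of $\EE$ and every test form $\phi$,
\[
\Big|\Big\langle \frac{(f^n)^*[A]}{d^n\deg A}-S,\ \phi\Big\rangle\Big|\le C_A\Big(\frac\lambda d\Big)^n\|\phi\|_{C^2}.
\]
\end{itemize}
\end{thmE}

Thus the pullbacks of a hypersurface either equidistribute exponentially fast or stay away from $S$. The main step is the following estimate. For a homogeneous polynomial $P$, or a tuple of them, write $\|P\|(y)=|P(\hat y)|/|\hat y|^{\deg P}$, where $\hat y\in\C^{k+1}$ lies over $y$. Let $\|\psi\|_*=\inf\{a>0:\int e^{|\psi|/a}\,d\vol\le2\}$. This Orlicz norm dominates a multiple of each $L^p$ norm with $p<\infty$.

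\begin{thmV}
There is $\lambda\in(1,d)$, depending only on $f$, such that for every homogeneous polynomial $P\ne0$ that does not vanish identically on any member of $\EE$,
\[
\big\|\log\|P\|\circ f^n\big\|_*\le C_P\lambda^n\qquad(n\ge0).
\]
\end{thmV}

\subsection{Earlier work}
The Equidistribution Theorem of \cite{BLR} concerns curves in $\CP^2$. It assumes that $I(f)\neq\emptyset$, that the volume exponent is less than $d$ on $I(f)$, and that certain periodic orbits do not occur. It gives a sufficient condition for convergence, with no rate. Its exceptional set may also contain singular points of backward invariant curves. The theorem above needs none of these hypotheses and only the one kind of exceptional subvariety.

Necessary and sufficient conditions were known for birational maps of $\CP^2$, from work of Diller \cite{Dil} and Favre-Guedj \cite{FG}, and for endomorphisms of $\CP^2$, by Favre-Jonsson \cite{FJ1,FJ2}. For rational maps in any dimension, Guedj \cite{Gu} proved convergence when all Lelong numbers of $\Theta$ vanish.

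For endomorphisms of $\CP^k$, Dinh and Sibony \cite{DS} found a sufficient condition and pointed out that the sharp criterion was open for $k\ge3$. Parra \cite{P} gave sufficient conditions in terms of Lelong numbers along finite families of subvarieties, and conjectured a converse for one of his families. Part (a) provides a criterion of this form, so it appears to be new even for endomorphisms when $k\ge3$. We do not compare $\EE$ with Parra's family. Taflin \cite{Ta} proved exponential convergence for endomorphisms, with any prescribed $\lambda\in(1,d)$, outside an exceptional family that depends on $\lambda$. Part (b) allows indeterminacy and has the optimal exceptional family, but our $\lambda$ is not explicit.

Several ingredients of the proof come from elsewhere. The reduction to volume estimates goes back to Forn\ae ss and Sibony (see \cite{Si}), and induction over invariant subvarieties is used in \cite{DS,P,Ta}. The action on valuations was introduced in this setting in \cite{FJ2}. Our gauges are modeled on Temkin's seminorms on differential forms \cite{Te}, and Lemma \ref{lem:T} is a version of an inequality of Tougeron \cite{To}. Proposition \ref{prop:finite} is in the spirit of the Noetherian arguments of Dinh \cite{Di} and Gignac \cite{Gi}. Lemma \ref{lem:G} is due to Guedj \cite{Gu}. Demailly's approximation was used by Parra \cite{P} to pass from hypersurfaces to currents, and we use multiplier ideals for the same purpose.

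Indeterminacy is handled by the following observation. If a valuation keeps growing at the maximal rate $d^n$, then the Bezout Theorem forces its limits to be centered off $I(f)$.

\subsection{Structure of the paper}
In \S\ref{sec:gauge} we introduce gauges, which record the rate at which an orbit contracts functions and differential forms. In \S\ref{sec:super} we describe their long-term behavior. In \S\ref{sec:vol} we return to complex orbits and prove the Volume Theorem. The Equidistribution Theorem follows in \S\ref{sec:proof}. In \S\ref{sec:lattices} we compute $\EE$ for every hierarchical lattice. The appendix lists questions that we do not settle.

\subsection{Basic notation and terminology}
We put $dd^c=\frac i\pi\partial\bar\partial$, and normalize $\omega$ so that $\vol=\omega^k$ is a probability measure. Let $F$ be a homogeneous lift of $f$ of degree $d$. By algebraic stability, $I(f^n)=\{F^n=0\}$. A subvariety is \emph{invariant} if it is $\CP^k$ or is regular periodic of period one. For each subvariety we fix finitely many homogeneous \emph{generators} of its ideal. A \emph{chart} is one of the $k+1$ standard affine charts, with coordinates $z_1,\dots,z_k$, and $dz_J=\bigwedge_{j\in J}dz_j$. The letter $C$ denotes constants that may change from line to line.

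\section{Gauges}\label{sec:gauge}

\subsection{Definition}
Let $X\subset\CP^k$ be a subvariety of dimension $m$. A \emph{gauge} on $X$ is a real function $w$ on the non-zero rational $j$-forms of $X$, $0\le j\le m$, extended by $w(0)=\infty$, such that for functions $\varphi$ and forms $\eta,\eta'$:
\begin{itemize}
\item[(G1)] $w=0$ on $\C^*$, and $w(\varphi\eta)=w(\varphi)+w(\eta)$;
\item[(G2)] $w(\eta+\eta')\ge\min(w(\eta),w(\eta'))$ and $w(\eta\wedge\eta')\ge w(\eta)+w(\eta')$;
\item[(G3)] $w(d\varphi)\ge w(\varphi)$.
\end{itemize}
On $\C(X)$ a gauge is a valuation, so it has a \emph{center} on $X$ and on every resolution of $X$. A form that is regular at the generic point of the center has $w\ge0$.

Every subvariety $Z\subsetneq X$ is the center of an integer-valued gauge. Indeed, take a prime divisor $E$ that maps onto $Z$, on a resolution of $X$, with local equation $e$. Let $w(\eta)$ be the largest $a$ for which $e^{-a}\eta$ has at most a logarithmic pole at the generic point of $E$.

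A chart is \emph{admissible} for $w$ if it meets $X$ and $w(z_j)\ge0$ for all $j$. In such a chart we dehomogenize a homogeneous polynomial $P$, restrict it to $X$, and call the value of $w$ on it $w\br P\in[0,\infty]$. For a tuple of polynomials we take the minimum. We also put
\[
s_Z(w):=w\br{\text{generators of }Z},\qquad b_j(w):=\min_{|J|=j}w(dz_J),\qquad b(w):=b_m(w),
\]
with $s_{\CP^k}=\infty$. These numbers do not depend on the admissible chart. The center lies in $Z$ if and only if $s_Z(w)>0$. We give the set of gauges the topology of pointwise convergence. Admissibility is a closed condition and there are finitely many charts, so $w\br P$, $s_Z$ and $b_j$ are continuous.

\subsection{Degree bounds}
The first lemma applies to a gauge in an admissible chart. We state it more generally for use in \S\ref{sec:vol}.

\begin{lem}\label{lem:T}
Let $w$ be a $[0,\infty]$-valued function on the polynomial forms of a chart that meets $X$. Suppose that $w$ satisfies {\rm(G1)--(G3)}, that $w=\infty$ on the ideal of $X$, and that $w(dz_J)\le b<\infty$ for some $J$ with $|J|=m$. Then the functions $z_J=(z_j)_{j\in J}$ are algebraically independent on $X$, and
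\[
w(P)\le b\,\deg X\,\deg P
\]
for every polynomial $P$ that does not vanish identically on $X$.
\end{lem}

\begin{proof}
The case $m=0$ is trivial. If $Q$ is a polynomial in $z_J$ and $j\in J$, then
\[
w(Q)\le w(dQ\wedge dz_{J\setminus j})=w(\partial_jQ)+w(dz_J).
\]
By induction on the degree, $w(Q)\le b\deg Q$ for $Q\neq0$. This proves the independence.

For non-constant $P$, the image of $X$ under $(z_J,P)$ is dense in an irreducible hypersurface $\{A=0\}\subset\C^{m+1}$. A generic line in $\C^{m+1}$ pulls back to the intersection of $m-1$ hyperplanes with a hypersurface of degree $\deg P$. So $\deg A\le\deg X\deg P$ by the Bezout Theorem. The polynomial $A(z_J,0)$ is non-zero, and it is a multiple of $P$ modulo the ideal of $X$. Hence $w(P)\le w(A(z_J,0))\le b\deg A$.
\end{proof}

\begin{lem}\label{lem:compact}
For every rational form $\eta\ne0$ on $X$ there is $C_\eta$ such that $|w(\eta)|\le C_\eta b(w)$ for all gauges $w$. Consequently, the sets $\{w: b(w)\le C\}$ are compact.
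\end{lem}

\begin{proof}
There are finitely many choices of an admissible chart and of $J$ with $w(dz_J)=b(w)$, so we may fix them. Lemma \ref{lem:T} gives the bound for functions, and hence for $m$-forms. Any $\eta$ is a combination of the $dz_{J'}$, $J'\subset J$, with rational coefficients, so $w(\eta)\ge-Cb(w)$. For the upper bound, fix $\eta'$ such that $\eta\wedge\eta'$ is a non-zero $m$-form, and use $w(\eta)\le w(\eta\wedge\eta')-w(\eta')$. Compactness follows from Tychonoff's Theorem, since (G1)--(G3) are closed conditions.
\end{proof}

If $X$ is invariant, then $(f_*w)(\eta):=w(f^*\eta)$ defines a continuous map on its gauges, and
\begin{equation}\label{eq:push}
(f^n_*w)\br P=w\br{P\circ F^n}-\deg P\cdot w\br{F^n}.
\end{equation}
If the center $Z$ of $w$ is not contained in $I(f)$, then the center of $f_*w$ is the closure of $f(Z\setminus I(f))$.

\begin{lem}\label{lem:growth}
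If $X$ is invariant, there is $C$ such that for all gauges $w$ on $X$ and all $n$,
\[
b(f^n_*w)\le Cd^n\,b(w),\qquad\text{and}\qquad \sum_{n\ge0}d^{-n-1}(f^n_*w)\br F\le \deg X\cdot b(w).
\]
\end{lem}

\begin{proof}
Take admissible charts with coordinates $z$ for $w$ and $z'$ for $f^n_*w$. Choose $J$ with $w(dz_J)=b(w)$, and $J'$ with $|J'|=m$ and $dz'_{J'}\ne0$ on $X$. Then $(f^n)^*dz'_{J'}=\eta/Q^{2m}$, where $Q$ is a component of $F^n$ and $\eta$ is a polynomial form with coefficients of degree at most $2md^n$. Neither vanishes identically on $X$. Since $w(Q)\ge0$, we have $b(f^n_*w)\le w(\eta)$.

On $X$, every coordinate $m$-form is a fixed rational multiple of $dz_J$. Clearing these fixed denominators gives $Q_0\eta=P\,dz_J$ on $X$, where $Q_0,P$ are polynomials, non-zero on $X$, and $\deg P\le Cd^n$. By Lemma \ref{lem:T}, $w(\eta)\le w(P)+b(w)\le Cd^nb(w)$.

By \eqref{eq:push} applied to the components of $F$, the sum of the first $n$ terms of the series is $d^{-n}w\br{F^n}$. Some component of $F^n$ is non-zero on $X$, so Lemma \ref{lem:T} bounds this by $\deg X\cdot b(w)$.
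\end{proof}

\subsection{Stability under perturbation}
Let $\K\supset\C$ be an algebraically closed field, complete for a real valuation $v$ that is trivial on $\C$. We normalize homogeneous coordinates of points of $\CP^k(\K)$ to have minimal valuation $0$, and put
\[
v(x,x'):=\min_{i,j}v(x_ix'_j-x_jx'_i),\qquad s_Z(x):=\min\{v(P(x)):P\text{ a generator of }Z\}.
\]
A point $y\in X(\K)$ \emph{represents} a gauge $w$ if $v(\varphi(y))=w(\varphi)$ for all $\varphi\in\C(X)$.

\begin{lem}\label{lem:stab}
There is $C_0=C_0(X)\ge1$ with the following property. If $y$ represents $w$ and $x\in\CP^k(\K)$ satisfies $v(x,y)>C_0b(w)$, then $w$ is represented by a point $y'\in X(\K)$ with
\[
v(x,y')\ge s_X(x)-C_0b(w).
\]
\end{lem}

\begin{proof}
Work in an admissible chart with $w(dz_J)=b:=b(w)$. For $l\notin J$, let $Q_l(z_J,z_l)=0$ be the irreducible equation relating these coordinates on $X$. By Lemma \ref{lem:T} we can choose $C_0$, depending only on $X$, so that $w(\partial Q_l/\partial z_l)\le(C_0-1)b$ for all $l\notin J$.

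The derivations $\partial_j$, $j\in J$, extend to $\C(X)$. Since $\partial_j\varphi\,dz_J=\pm d\varphi\wedge dz_{J\setminus j}$, they satisfy $w(\partial_j\varphi)\ge w(\varphi)-b$. Put $h=z_J(x)-z_J(y)$, so that $v(h_j)>C_0b$. The Taylor series
\[
\varphi\longmapsto\sum_\alpha(\partial^\alpha\varphi)(y)\,h^\alpha/\alpha!
\]
converges and defines a $\C$-algebra homomorphism $\C(X)\to\K$. Its terms with $\alpha\ne0$ have valuation greater than $w(\varphi)+(C_0-1)b$. So it defines a point $y'$ that represents $w$, with $z_J(y')=z_J(x)$ and $v(y,y')>(C_0-1)b$.

For $l\notin J$ we have $Q_l(y')=0$, and hence
\[
Q_l(x)=(z_l(x)-z_l(y'))\,\Delta,
\]
where $\Delta$ is a divided difference of $Q_l$. It differs from $(\partial Q_l/\partial z_l)(y)$ by an element of valuation greater than $(C_0-1)b$. Therefore $v(\Delta)\le(C_0-1)b$. Since $v(Q_l(x))\ge s_X(x)$, the lemma follows.
\end{proof}

\section{Superattracting periodic subvarieties}\label{sec:super}

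Let $Z$ be regular periodic. If $P$ vanishes on $Z_n$, then all derivatives of $P\circ F^n$ of order less than $c_n(Z)$ vanish on $Z$. Comparing with the degree gives $c_n(Z)\le Cd^n$. We also have $c_n\ge1$ and $c_{n+l}(Z)\ge c_n(Z)c_l(Z_n)$. So $c_n(Z)$ is non-decreasing, and $c_\infty(Z)\le d$ exists.

Let $\EE'\subset\EE$ consist of those $Z$ for which $\inf_nd^{-n}c_n(Z)>0$. By the inequalities above, both families are unions of cycles, and they do not change when $f$ is replaced by an iterate. We will see in Proposition \ref{prop:equal} that they coincide.

\subsection{Finiteness}

\begin{prop}\label{prop:finite}
The family $\EE'$ is finite.
\end{prop}

\begin{proof}
Suppose that $\EE'$ contains distinct cycles $\mathcal C_1,\mathcal C_2,\dots$. For an algebraic set $Y$, let $\mu_i(Y)$ be the proportion of the members of $\mathcal C_i$ that lie in $Y$. Let $\mu$ be the limit of the $\mu_i$ along a free ultrafilter. Then $\mu(Y\cup Y')=\mu(Y)+\mu(Y')-\mu(Y\cap Y')$.

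Choose a subvariety $X$ of least dimension with $\mu(X)>0$. It contains members of $\EE'$, so its images $X_n$ are defined, and $\mu(X_n)\ge\mu(X)$. By minimality they all have the same dimension, and distinct ones intersect in sets with $\mu=0$. Hence there are only finitely many of them. Replacing $X$ by one of them, we may assume that $X$ is invariant under some $h=f^p$.

Let $\Sigma\subsetneq X$ be an algebraic set outside of which $X$ is smooth and $h|_X$ is a local isomorphism into the smooth part of $X$. Then $\mu(\Sigma)=0$. If the center of a gauge $w$ on $X$ is not in $\Sigma$, then $b(w)$ is the value of $w$ on a local generator of the canonical bundle, so $b(h_*w)=b(w)$. For every $w$, Lemma \ref{lem:growth} gives $b(h_*w)\le\Lambda b(w)$, with a constant $\Lambda>1$.

Let $Z\in\EE'$ with $Z\subsetneq X$, and let $w$ be an integer-valued gauge centered at $Z$. For each member of the cycle of $Z$ inside $X$, fix a polynomial that vanishes on it but not on $X$. If $P$ is the one for $Z_{pj}$, then \eqref{eq:push} and Lemma \ref{lem:T} give
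\[
c_{pj}(Z)\le (h^j_*w)\br P\le C\,b(h^j_*w).
\]
The left side is at least a positive multiple of $d^{pj}$. Hence the frequency of the $j$ with $Z_{pj}\subset\Sigma$ is at least $\kappa:=p\log d/\log\Lambda$.

The members of $\mathcal C_i$ inside $X$ are permuted by $h$. It follows that $\mu_i(\Sigma)\ge\kappa\mu_i(X)$ whenever $X\notin\mathcal C_i$. So $\mu(\Sigma)>0$, a contradiction.
\end{proof}

Until the end of \S\ref{ss:orbits} we replace $f$ by an iterate for which all members of $\EE'$ are invariant. We put $\XX:=\EE'\cup\{\CP^k\}$, and fix $\delta\in(0,1]$ such that
\begin{equation}\label{eq:delta}
c_n(Z)\ge\delta d^n\qquad(Z\in\EE',\ n\ge0).
\end{equation}

\subsection{Attraction inside an invariant subvariety}
Maximal attraction to $Z$ within a member of $\XX$ implies maximal attraction to $Z$ in the whole space.

\begin{lem}\label{lem:transfer}
Let $w$ be a gauge on $X\in\XX$ whose center $Z\subsetneq X$ is regular periodic, and let $\eps>0$. Suppose that $Z_n=Z$ and $s_Z(f^n_*w)\ge\eps d^n$ for all $n$ in an infinite set $\mathcal N$ with bounded gaps. Then $Z\in\EE'$.
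\end{lem}

\begin{proof}
Let $\K$ be a complete algebraically closed extension of the valued field $(\C(X),w)$. The tautological point $y\in X(\K)$ represents $w$. By Lemma \ref{lem:growth}, $b(f^n_*w)\le C_1d^n$ for some $C_1$. Choose $s\in v(\K^*)$ so large that
\[
\sigma:=\delta s-C_0C_1>\max(C_0C_1d,\ \eps),
\]
with $C_0$ from Lemma \ref{lem:stab}. Let $x\in\CP^k(\K)$ be any point with $v(x,y)\ge s$.

Since $Z\not\subset I(f^n)$, the vector $F^n(x)$ is normalized. If $X\neq\CP^k$ and $P$ is a generator of $X$, then expanding $P\circ F^n$ at $y$ and using \eqref{eq:delta} gives
\begin{equation}\label{eq:near}
s_X(f^nx)\ge\delta s\,d^n .
\end{equation}
This is trivially true for $X=\CP^k$.

We claim that $f^n_*w$ is represented by a point $y_n$ with $v(f^nx,y_n)\ge\sigma d^n$. Take $y_0=y$. Given $y_n$, the point $f(y_n)$ represents $f^{n+1}_*w$. The map $F$ has complex coefficients and keeps $f^nx$ and $y_n$ normalized, so
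\[
v(f^{n+1}x,f(y_n))\ge\sigma d^n>C_0\,b(f^{n+1}_*w).
\]
Lemma \ref{lem:stab} and \eqref{eq:near} now provide $y_{n+1}$.

For $n\in\mathcal N$ the claim gives $s_Z(f^nx)\ge\eps d^n$. Let $P$ be a generator of $Z$, and let $H$ be $P\circ F^n$ written in an admissible chart for $w$. Then $v(H(x))\ge\eps d^n$ on the whole polydisc $v(x,y)\ge s$. The non-Archimedean maximum principle yields
\[
w(\partial^\alpha H)+|\alpha|s\ge\eps d^n\qquad\text{for all }\alpha\in\mathbb N^k .
\]
Thus $\partial^\alpha H$ vanishes on the center $Z$ when $|\alpha|<\eps d^n/s$. That is, $c_n(Z)\ge\eps d^n/s$ for $n\in\mathcal N$. Since $c_n$ is non-decreasing and $\mathcal N$ has bounded gaps, $Z\in\EE'$.
\end{proof}

\subsection{Asymptotic behavior of a gauge}

\begin{prop}\label{prop:limit}
Let $w$ be a gauge on $X\in\XX$. There exist $Z\in\XX$ with $Z\subset X$, a number $\eps>0$, and a sequence of integers $n\to\infty$ along which
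\[
b_{\dim Z}(f^n_*w)=o(d^n)\qquad\text{and}\qquad s_Z(f^n_*w)\ge\eps d^n .
\]
\end{prop}

\begin{proof}
Let $\mathsf T=d^{-1}f_*$. By Lemmas \ref{lem:compact} and \ref{lem:growth}, the orbit $\mathsf T^nw$ is relatively compact. Its set of cluster points contains a minimal non-empty compact invariant set $\MM$. We have $\mathsf T\MM=\MM$, and every orbit in $\MM$ is dense in $\MM$.

By the second part of Lemma \ref{lem:growth}, $(\mathsf T^nw)\br F\to0$. So $u\br F=0$ for all $u\in\MM$, and by \eqref{eq:push} also $u\br{F^n}=0$. Hence the centers of elements of $\MM$ lie in no $I(f^n)$, and $\mathsf T$ acts on them by $f$.

Choose $u\in\MM$ whose center $Z$ has least dimension $r$, and choose $0<\eps<s_Z(u)$. By minimality and compactness, $u$ returns to the open set $\{s_Z>\eps\}$ with bounded gaps. At a return time $n$ we have $Z_n\subset Z$, and so $Z_n=Z$ by the choice of $r$. Therefore either $Z=X$, or $Z\in\EE'$ by Lemma \ref{lem:transfer}. In both cases $Z\in\XX$.

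Since $u$ is a cluster point of $\mathsf T^nw$, it remains to prove that $b_r(u)=0$. In an admissible chart for $u$, choose a coordinate $r$-form $\zeta$ whose restriction to $Z$ is non-zero. Fix a resolution $\pi:\tilde X\to X$, and cover $\tilde X$ by finitely many Zariski open sets on which the canonical bundle has generators $\Omega_i$. By Lemma \ref{lem:compact}, there is $C$ with $u'(\Omega_i)\le C$ for all $u'\in\MM$ and all $i$.

Given $j$, write $u=\mathsf T^ju'$ with $u'\in\MM$, and let $\tilde Z$ be the center of $u'$ on $\tilde X$. The map $f^j\circ\pi$ is regular at the generic point of $\tilde Z$ and maps $\tilde Z$ dominantly to $Z$. So $\eta=(f^j\circ\pi)^*\zeta$ is regular at that point, and its restriction to $\tilde Z$ is non-zero. One of its coefficients in local coordinates is therefore a unit. Hence $\eta\wedge\eta'=\Omega_i$ for some $i$ and some form $\eta'$ regular at that point. It follows that
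\[
d^j\,b_r(u)\le d^j\,u(\zeta)=u'(\eta)\le u'(\Omega_i)\le C .
\]
Letting $j\to\infty$ gives $b_r(u)=0$.
\end{proof}

\section{Volume estimates}\label{sec:vol}

\subsection{Frames and their limits}
A \emph{frame} is a pair $\xi=(y,D)$, where $y\in\CP^k\setminus\bigcup_nI(f^n)$ and $D:\C^k\to T_y\CP^k$ is linear. Its image is $f\xi=(f(y),Df(y)\circ D)$. For a rational form $\eta$ that is regular at $y$, let $|\eta|_\xi$ be the Euclidean norm of $D^*\eta(y)$. In analogy with gauges, put
\[
b_j(\xi):=-\log\|\Lambda^jD\|,\qquad s_Z(\xi)=s_Z(y):=-\log\max\{\|P\|(y):P\text{ a generator of }Z\}.
\]
Let $\Phi$ be a finite set of non-zero rational functions on $\CP^k$. We call $\xi$ \emph{$\Phi$-tame} if every $\varphi\in\Phi$ is regular at $y$ and satisfies $|d\varphi|_\xi\le|\varphi(y)|$. For $X\in\XX$ and $\beta,M\ge1$, the pair $(\xi,\beta)$ is \emph{$(X,M)$-adapted} if
\[
b_{\dim X}(\xi)\le\beta\qquad\text{and}\qquad s_X(\xi)\ge M\beta .
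\]
Informally, $D$ has $\dim X$ directions that are not too strongly contracted, and $y$ is much closer to $X$ than this scale of contraction.

\begin{lem}\label{lem:net}
Let $X\in\XX$, and let $(\xi_i,\beta_i)$ be a net of $(X,M_i)$-adapted pairs, $\xi_i=(y_i,D_i)$, with $\beta_i,M_i\to\infty$. Suppose that for each $\Phi$ the frames $\xi_i$ are eventually $\Phi$-tame. Then there are a subnet and a gauge $w$ on $X$ with $b(w)\le1$ such that, for all $P$, $Z$, $n\ge0$ and $j\le\dim X$,
\[
\frac{-\log\|P\|(y_i)}{\beta_i}\to w\br P,\qquad
\frac{b_j(f^n\xi_i)}{\beta_i}\to b_j(f^n_*w),\qquad
\frac{s_Z(f^n\xi_i)}{\beta_i}\to s_Z(f^n_*w).
\]
\end{lem}

\begin{proof}
Pass to a universal subnet. Then the $y_i$ eventually lie in the closed unit polydisc of one chart, and this chart meets $X$. For each polynomial form $\eta$, the limit
\begin{equation}\label{eq:w}
w(\eta):=\lim\ -\beta_i^{-1}\log|\eta|_{\xi_i}
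\end{equation}
exists. Tameness gives (G3). It also gives $|dz_l|_{\xi_i}\le1$ eventually, so $w\ge0$. Properties (G1) and (G2) are immediate.

On the polydisc, $\|\Lambda^jD\|$ is comparable to $\max_{|J|=j}|dz_J|_\xi$. So adaptedness gives $w(dz_J)\le1$ for some $J$ with $|J|=\dim X$. It also gives $w=\infty$ on the ideal of $X$. By Lemma \ref{lem:T}, $w$ is finite on all other polynomials.

Suppose that a polynomial form restricts to zero on $X$. After multiplication by a polynomial that is non-zero on $X$, it is a sum of forms $P\eta$ and $dP\wedge\eta$ with $P$ in the ideal of $X$. So its value is $\infty$. Thus $w$ induces a function on the rational forms of $X$ that satisfies (G1)--(G3). It is finite on non-zero forms, by the argument of Lemma \ref{lem:compact}, so it is a gauge. Moreover, \eqref{eq:w} holds for all rational forms of $\CP^k$ that are regular at the generic point of $X$.

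For given $n$, one fixed component of $F^n$ eventually has the largest modulus at $y_i$. It is non-zero on $X$, because some component is. The corresponding chart is admissible for $f^n_*w$, and its closed unit polydisc eventually contains $f^n(y_i)$. Applying \eqref{eq:w} to the pullbacks of polynomial forms in this chart gives the stated limits.
\end{proof}

\begin{lem}\label{lem:P}
Let $X\in\XX$, and let $P$ be homogeneous and not identically zero on $X$. There are $M$ and $\Phi$ such that
\[
-\log\|P\|(y)\le(1+\deg X\deg P)\,\beta
\]
whenever $\xi=(y,D)$ is $\Phi$-tame, $\beta\ge M$, and $(\xi,\beta)$ is $(X,M)$-adapted.
\end{lem}

\begin{proof}
Otherwise there is a counterexample for each pair $(M,\Phi)$. These form a net as in Lemma \ref{lem:net}, and its limit violates Lemma \ref{lem:T}.
\end{proof}

\subsection{Finding a good iterate}

\begin{prop}\label{prop:step}
There exist $N$, $\Phi_0$, $\beta_*$ and constants $M_X\ge1$, $X\in\XX$, with the following property. Suppose that $\xi$ is $\Phi_0$-tame, $\beta\ge\beta_*$, and $(\xi,\beta)$ is $(X,M_X)$-adapted. Then there are $1\le n\le N$, a member $Z\subset X$ of $\XX$, and
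\[
\beta\le\beta'\le\tfrac12d^n\beta
\]
such that $(f^n\xi,\beta')$ is $(Z,M_Z)$-adapted. If $Z=X$, then moreover $s_X(f^n\xi)/\beta'\ge2s_X(\xi)/\beta$.
\end{prop}

\begin{proof}
By the \L ojasiewicz inequality there is $L\ge1$ with $\dist(y,X)\le Ce^{-s_X(y)/L}$ for all $X\in\EE'$. Put $\theta=\delta/(4L)$.

We choose $M_X$ by induction on $m=\dim X$. We claim that there are $N,M,\Phi$ such that every $(X,M)$-adapted pair with $\xi$ $\Phi$-tame and $\beta\ge M$ satisfies one of the following for some $1\le n\le N$:
\begin{itemize}
\item[(i)] $\theta d^n\ge1$ and $b_m(f^n\xi)\le\theta d^n\beta$;
\item[(ii)] the conclusion of the proposition holds with some $Z\subsetneq X$.
\end{itemize}
If not, the counterexamples form a net indexed by $(N,M,\Phi)$. Let $w$ be a limit given by Lemma \ref{lem:net}, and apply Proposition \ref{prop:limit} to it. If $Z=X$, there is $n$ with $\theta d^n\ge1$ and $b_m(f^n_*w)<\theta d^n$. Then (i) holds eventually along the subnet. If $Z\ne X$, put $\kappa=\min(\frac12,\eps/(2M_Z))$. There is $n$ with
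\[
\kappa d^n\ge1,\qquad b_{\dim Z}(f^n_*w)<\kappa d^n,\qquad s_Z(f^n_*w)>M_Z\kappa d^n .
\]
Then (ii) holds eventually, with $\beta'=\kappa d^n\beta$. Both cases are contradictory, which proves the claim.

In case (i) we take $Z=X$ and $\beta'=\theta d^n\beta$. It remains to bound $s_X(f^n\xi)$ from below, and there is nothing to prove if $X=\CP^k$. Otherwise, for a generator $P$ of $X$, Taylor's formula at a nearest point of $X$ gives
\[
\|P\|(f^ny)=\frac{\|P\circ F^n\|(y)}{\|F^n\|(y)^{\deg P}}\le C\,\frac{\dist(y,X)^{c_n(X)}}{\|F^n\|(y)^{\deg P}}\qquad(n\le N).
\]
After enlarging $M$ and $\Phi$, Lemma \ref{lem:P} gives $-\log\|F^n\|(y)\le C\beta$ for $n\le N$. By \eqref{eq:delta},
\[
s_X(f^n\xi)\ge4\theta d^n s_X(\xi)-C\beta .
\]
For $M_X\ge M$ large enough, the right side is at least $2\theta d^ns_X(\xi)$, as required. Finally, $\XX$ is finite, so $N$, $\Phi_0$ and $\beta_*$ can be taken independent of $X$.
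\end{proof}

\subsection{The estimate along orbits}\label{ss:orbits}

\begin{prop}\label{prop:tail}
There is $\lambda_0\in[1,d)$ such that for every homogeneous $P\ne0$ there are $C,\tau_0$ with the following property. For $n\ge0$ and $\tau\ge\tau_0$, every $x$ outside a set of volume at most $Cd^ne^{-\tau}$ satisfies one of:
\begin{itemize}
\item[(i)] $-\log\|P\|(f^nx)\le C\lambda_0^n\tau$;
\item[(ii)] $s_X(f^lx)\ge\tau$ for some $l\le n$ and some $X\in\EE'$ on which $P$ vanishes.
\end{itemize}
\end{prop}

\begin{proof}
Let $N$ be as in Proposition \ref{prop:step}, and put $\lambda_0=2^{-1/N}d$. We define integers $R_m$ and $T_m\ge1$ for $0\le m\le k$, starting with $R_0=N$. Given $R_m$, choose $T_m$ so that Lemma \ref{lem:P} holds with $M=2^{T_m}$ for all the polynomials $P\circ F^r$, $r\le R_m$, and all $m$-dimensional $X\in\XX$ on which $P$ does not vanish identically. This is possible since $X$ is invariant. Then put $R_{m+1}=R_m+NT_m$. Let $\Phi$ contain $\Phi_0$ and the finitely many sets supplied by the lemma. Let $\tau_0$ exceed $\beta_*$ and all the $2^{T_m}$.

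Consider the frame $\xi=(x,D)$, where $e^\tau D$ is an isometry. Apart from a null set of $x$, the frame $f^l\xi$ is $\Phi$-tame when $\|d\psi(x)\|\le e^\tau|\psi(x)|$ for all $\psi=\varphi\circ f^l$, $\varphi\in\Phi$. For any rational function $\psi\ne0$,
\[
\int_{\CP^k}\frac{\|d\psi\|}{|\psi|}\,d\vol\le C\deg\psi .
\]
Indeed, on a coordinate line in a chart, $\partial_j\psi/\psi$ is a sum of at most $2\deg\psi$ terms $\pm1/(z_j-a)$. Their integrals over the unit disc are uniformly bounded, and Fubini's Theorem applies. By the Chebyshev inequality, all the frames $f^l\xi$ with $l\le n$ are $\Phi$-tame, except for $x$ in a set of volume at most $Cd^ne^{-\tau}$. Fix $x$ outside this set.

With $\beta_0=k\tau$, the pair $(\xi,\beta_0)$ is $(\CP^k,M_{\CP^k})$-adapted. Apply Proposition \ref{prop:step} repeatedly. We obtain times $0=n_0<\dots<n_q\le n$ with gaps at most $N$ and $n-n_q<N$. We also obtain members $\CP^k=X^0\supset\dots\supset X^q$ of $\XX$ and numbers $\beta_j$ such that $(f^{n_j}\xi,\beta_j)$ is $(X^j,M_{X^j})$-adapted and
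\[
\tau\le\beta_j\le2^{-j}d^{n_j}\beta_0\le k\lambda_0^n\tau .
\]
The ratio $\rho_j=s_{X^j}(f^{n_j}\xi)/\beta_j$ is at least $1$, and it at least doubles at each step with $X^{j+1}=X^j$.

Let $j$ be the last index for which $\rho_j\ge2^{T_m}$, where $m=\dim X^j$. It exists because $\rho_0=\infty$. By the doubling property, all later indices belong to subvarieties of dimensions $m'<m$, and at most $T_{m'}$ of them belong to dimension $m'$. Hence $r:=n-n_j\le R_m$.

If $P$ vanishes on $X^j$, then (ii) holds with $l=n_j$. Otherwise Lemma \ref{lem:P} gives $-\log\|P\circ F^r\|(f^{n_j}x)\le C\beta_j$. Since $\|F^r\|$ is bounded above,
\begin{equation}\label{eq:r}
\|P\circ F^r\|\le C\,\|P\|\circ f^r ,
\end{equation}
and (i) follows.
\end{proof}

\subsection{Completing the proof of the Volume Theorem}

\begin{prop}\label{prop:equal}
We have $\EE=\EE'$. In particular, $\EE$ is finite.
\end{prop}

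\begin{proof}
Let $Z\notin\EE'$ be regular periodic. Pass to an iterate for which $Z$ and all members of $\EE'$ are invariant. Choose $P$ that vanishes on $Z$ but not on any $X\in\EE'$ with $X\not\subset Z$. The members of $\EE'$ on which $P$ vanishes are then proper subvarieties of $Z$.

Fix $n$, and choose $z\in Z\setminus I(f^n)$ such that $z,\dots,f^n(z)$ avoid these subvarieties. Let $B$ be the ball of radius $e^{-\tau/(4k)}$ around $z$. For large $\tau$, its volume exceeds $Cd^ne^{-\tau}$, and alternative (ii) of Proposition \ref{prop:tail} fails on it. So (i) holds at some point of $B$. On the other hand, $-\log\|P\|\circ f^n\ge c_n(Z)\tau/(4k)-O(1)$ on $B$ as $\tau\to\infty$. Hence $c_n(Z)\le4kC\lambda_0^n$, with $C$ independent of $n$, and so $Z\notin\EE$.
\end{proof}

\begin{proof}[Proof of the Volume Theorem]
Suppose first that the members of $\EE$ are invariant. Alternative (ii) of Proposition \ref{prop:tail} is then excluded by the hypothesis on $P$. Fix $\lambda\in(\lambda_0,d)$, and take $\tau=\tau_0+n\log d+\tau'$. We get
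\[
\vol\{-\log\|P\|\circ f^n>C\lambda^n(1+\tau')\}\le Ce^{-\tau'}\qquad(\tau'\ge0).
\]
As $\|P\|$ is bounded above, this gives the required bound.

In general, the members of $\EE$ are invariant under some $f^p$. Since $f$ permutes $\EE$, the polynomials $P\circ F^r$, $0\le r<p$, also satisfy the hypothesis. Apply the first case to them and to $f^p$, and use \eqref{eq:r}.
\end{proof}

\section{Proof of the Equidistribution Theorem}\label{sec:proof}

We work with the original map $f$. By Proposition \ref{prop:equal}, $\EE$ is finite and satisfies \eqref{eq:delta} for some $\delta>0$.

\subsection{Hypersurfaces}
Put $g_n=d^{-n}\log\|F^n\|$, so that $d^{-n}(f^n)^*\omega=\omega+dd^cg_n$ and
\[
g_{n+1}-g_n=d^{-n-1}\log\|F\|\circ f^n .
\]
No member of $\EE$ lies in $I(f)$. So a generic linear combination $Q$ of the components of $F$ satisfies the hypothesis of the Volume Theorem. Since $\log\|Q\|-C\le\log\|F\|\le C$, the $g_n$ converge to a function $g$ with $S=\omega+dd^cg$ and
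\begin{equation}\label{eq:g}
\|g-g_n\|_*\le C(\lambda/d)^n .
\end{equation}
If $A=\{P=0\}$ contains no member of $\EE$, the Volume Theorem and \eqref{eq:g} give
\begin{equation}\label{eq:A}
\Big\|\frac{\log\|P\circ F^n\|}{d^n\deg P}-g\Big\|_*\le\Big\|\frac{\log\|P\|\circ f^n}{d^n\deg P}\Big\|_*+\|g_n-g\|_*\le C_P(\lambda/d)^n .
\end{equation}
Applying $dd^c$ proves (b).

\subsection{Necessity}
Let $z\notin\bigcup_nI(f^n)$, and suppose that $S$ has Lelong number $\nu>0$ at $z$. Each $g_n$ is bounded near $z$, so $\exp(2k|g-g_n|/\nu)$ is not integrable. This contradicts \eqref{eq:g} for large $n$. Each member of $\EE$ contains a point outside $\bigcup_nI(f^n)$, so $\nu(S,Z)=0$ for all $Z\in\EE$.

Now suppose that $\nu:=\nu(\Theta,Z)>0$ for some $Z\in\EE$. Near a point of $Z$, a local potential of $\Theta$ is at most $\nu\log\dist(\cdot,Z)+O(1)$. Given $n$, let $Z'$ be the member of the cycle of $Z$ with $Z'_n=Z$. Near a generic $z\in Z'$ we have $\dist(f^nx,Z)=O(\dist(x,z)^{c_n(Z')})$. Hence
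\[
\nu\big(d^{-n}(f^n)^*\Theta,\ Z'\big)\ge\delta\nu .
\]
Lelong numbers are upper semicontinuous under weak convergence. So every cluster value of the sequence has Lelong number at least $\delta\nu$ along some member of the cycle, and it cannot be $S$.

\subsection{Sufficiency}
A function $u$ is \emph{$\omega$-psh} if it is quasi-plurisubharmonic and $\omega+dd^cu\ge0$. Such functions with $\sup u=0$ form a bounded set in $L^1$.

\begin{lem}[Guedj]\label{lem:G}
If $u$ is $\omega$-psh, then $\|u\circ f^n\|_{L^1}=O(d^n)$.
\end{lem}

\begin{proof}
The operator $\mathcal Lu=d^{-1}(u\circ f+\log\|F\|)$ preserves $\omega$-psh functions, and $\mathcal L^nu=d^{-n}u\circ f^n+g_n$. We have $|\sup\mathcal Lu-d^{-1}\sup u|\le C$, uniformly in $u$. For the lower bound, use the $L^1$ bound on $u-\sup u$ and a small ball on which $f$ is biholomorphic. Hence $\sup\mathcal L^nu$ is bounded, and so $\mathcal L^nu$ is bounded in $L^1$. The same is true of $g_n$.
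\end{proof}

Let $\Jac f^n$ be the real Jacobian of $f^n$ with respect to $\vol$. The function $\Jac f$ is a constant multiple of $\|\det DF\|^2/\|F\|^{2k+2}$, so $\Jac f\ge C^{-1}\|\det DF\|^2$. The chain rule and Lemma \ref{lem:G} give
\begin{equation}\label{eq:J}
-\int\log\Jac f^n\,d\vol\le C_fd^n .
\end{equation}

Write $\Theta=\omega+dd^cu$ with $u\le0$, and assume that $\nu(\Theta,Z)=0$ for all $Z\in\EE$. Since $d^{-n}(f^n)^*\Theta=\omega+dd^c\mathcal L^nu$, it suffices to prove that $\|u\circ f^n\|_{L^1}=o(d^n)$.

Fix $p\ge1$. The holomorphic germs $\psi$ for which $|\psi|^2e^{-2pu}$ is locally integrable form a coherent ideal sheaf, by Nadel's Theorem. By Skoda's Theorem, this sheaf is trivial at points where the Lelong number of $u$ is less than $1/p$; see \cite{De} for both results. So its zero set is algebraic and contains no member of $\EE$. Choose $P\ne0$ that vanishes on this set but not on any member of $\EE$. After replacing $P$ by a power, the Nullstellensatz gives
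\[
h:=1+\|P\|^2e^{-2pu}\in L^1,\qquad\text{and}\qquad 0\le-u\le\frac{\log h}{2p}-\frac{\log\|P\|}{p}.
\]
Let $d_{\rm top}$ be the topological degree of $f$. By Jensen's inequality and a change of variables,
\[
\int\log\big((h\circ f^n)\Jac f^n\big)\,d\vol\le\log\Big(d_{\rm top}^{\,n}\int h\,d\vol\Big)=O(n).
\]
Together with \eqref{eq:J} and the Volume Theorem, this yields
\[
\limsup_{n\to\infty}d^{-n}\|u\circ f^n\|_{L^1}\le\frac{C_f}{2p}.
\]
Since $p$ is arbitrary, the Equidistribution Theorem is proved.\qed

\section{Applications to hierarchical lattices}\label{sec:lattices}

\subsection{The renormalization map}
Let $\Gamma$ be a generating graph. Give edges of type $++$, $+-$, $--$ the weights $U$, $V$, $W$. Let $U',V',W'$ be the total weights of the configurations on $\Gamma$ with spins $++$, $+-$, $--$ at $(a,b)$. This defines the Migdal-Kadanoff map $\hat R(U,V,W)=(U',V',W')$, which is homogeneous of degree $d$ and commutes with the exchange of $U$ and $W$. Let $R$ be the induced map of $\CP^2$. Summing over the spins inside each copy of $\Gamma$ gives, as in \cite{BLR},
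\begin{equation}\label{eq:Z}
\Zp_n(z,t)=\ell\circ\hat R^n(1,zt,z^2),\qquad \ell:=U+2V+W .
\end{equation}

Since $\Gamma$ is connected, $\hat R(U,0,W)=(U^d,0,W^d)$. So the line $L_0=\{V=0\}$ is invariant, and no $\hat R^n$ has a zero on it. Every curve meets $L_0$, hence the components of $\hat R^n$ have no common factor. Thus $R$ is algebraically stable of degree $d$. It is dominant, because the closure of its image is irreducible, contains $L_0$, and is not equal to $L_0$.

On the conic $L_1=\{UW=V^2\}$ the spins decouple. If $\alpha$ is the valence of $a$, then
\begin{equation}\label{eq:conic}
\hat R(1,z,z^2)=\prod_{\text{vertices }x\ne a,b}\big(1+z^{\operatorname{valence}(x)}\big)\cdot(1,z^\alpha,z^{2\alpha}).
\end{equation}
So $L_1$ is invariant too. Both $L_0$ and $L_1$ contain the fixed points $e=[1:0:0]$ and $e'=[0:0:1]$.

\subsection{The exceptional family}

\begin{prop}\label{prop:lattice}
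If $\Gamma$ consists of $d$ parallel edges, then $\EE$ consists of the three coordinate lines and their three intersection points. If $\Gamma$ is a path from $a$ to $b$, then $\EE=\{L_1\}$. For every other generating graph, $\EE=\emptyset$.
\end{prop}

\begin{proof}
In the first case $R=[U^d:V^d:W^d]$, and the statement is immediate. In all other cases $\Gamma$ has a vertex besides $a$ and $b$. Then $I(R)\ne\emptyset$ by \eqref{eq:conic}, and so $d_{\rm top}<d^2$; see \cite[Appendix A.1]{BLR}. Also $\alpha<d$, since otherwise every edge would contain $a$ and, by symmetry, $b$.

\emph{Points.} Suppose that a point $x$ of period $p$ belongs to $\EE$. If $R^p$ were finite at $x$, the local degree of $R^{pj}$ at $x$ would be at least $c_{pj}(x)^2\ge\delta^2d^{2pj}$. This exceeds $d_{\rm top}^{\,pj}$ for large $j$, which is impossible. So $R^p$ collapses a curve to $x$. That curve meets $L_0$, where $R^p$ is holomorphic, and hence $x\in L_0$. On $L_0$ the map is a power map, so $x$ is $e$ or $e'$. But \eqref{eq:conic} gives $c_n(e)=c_n(e')\le\alpha^n$, a contradiction.

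\emph{Curves.} Suppose that a curve $A=\{P=0\}$ of period $p$ belongs to $\EE$. For curves $c_{pj}=c_p^{\,j}$, so $c_p(A)=d^p$. Comparing degrees gives
\begin{equation}\label{eq:inv}
P\circ\hat R^p=\text{const}\cdot P^{d^p}.
\end{equation}
If $A$ avoids $e$ and $e'$, then $P(1,0,\zeta)$ is a non-constant polynomial with non-zero roots. Substituting $\zeta^{d^p}$ for $\zeta$ preserves the largest multiplicity of a root, which contradicts \eqref{eq:inv}. So by symmetry we may assume that $e\in A$. If $A\ne L_1$, then $P(1,z,z^2)$ vanishes at $0$ to a finite order $i>0$. Now \eqref{eq:conic} and \eqref{eq:inv} give $\alpha^pi=d^pi$, which is false. Hence $A=L_1$.

Finally, $L_1\in\EE$ if and only if $U'W'-V'^2$ is divisible by $(UW-V^2)^d$. On the line $(U,V,W)=(1+x,1-x,1+x)$ we have $UW-V^2=4x$ and $U'=W'$, and an edge with spins $\sigma,\sigma'$ has weight $1+x\sigma\sigma'$. Expanding the product of the weights shows that $U'-V'$ is a positive multiple of $\sum_Ex^{|E|}$. The sum is over the sets of edges $E$ whose vertices of odd valence are exactly $a$ and $b$. So $U'W'-V'^2$ vanishes at $x=0$ to order equal to the distance from $a$ to $b$. This distance is less than $d$ unless $\Gamma$ is a path from $a$ to $b$. For a path,
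\[
\begin{pmatrix}U'&V'\\V'&W'\end{pmatrix}=\begin{pmatrix}U&V\\V&W\end{pmatrix}^{d},
\]
and taking determinants shows that $L_1\in\EE$.
\end{proof}

In particular, for the tripod the pullbacks of every curve equidistribute.

\begin{proof}[Proof of the Global Lee-Yang-Fisher Theorem]
By Proposition \ref{prop:lattice}, the line $\{\ell=0\}$ contains no member of $\EE$. By \eqref{eq:A}, the functions $\psi_n=d^{-n}\log\|\ell\circ\hat R^n\|-g$ are $O((\lambda/d)^n)$ in every $L^p$ with $p<\infty$.

The map $\Psi(z,t)=[1:zt:z^2]$ extends to a dominant rational map of $\CP^2$ of degree two. A small negative power of its Jacobian is integrable. So H\"older's inequality, with $p$ large, gives
\[
\|\psi_n\circ\Psi\|_{L^1}\le C\|\psi_n\|_{L^p}=O((\lambda/d)^n).
\]
By \eqref{eq:Z}, the free energies converge at this rate to $\frac12G(1,zt,z^2)$, where $G(\hat y)=\log|\hat y|+g(y)$ is the Green potential of $R$. Moreover, $\frac1{2d^n}[\mathcal S_n]-\frac12\Psi^*S=\frac12dd^c(\psi_n\circ\Psi)$ on $\CP^2$, which proves the convergence of the currents.
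\end{proof}

\appendix
\section{Open problems}

Our $\lambda$ is obtained by compactness, and algebraic stability enters through the use of the lifts $F^n$. We have not settled the following questions.

\begin{problem}[\bf Optimal rate]
What is the infimum of the $\lambda$ for which the Volume Theorem holds?
\end{problem}

\begin{problem}[\bf Unstable maps]
Let $f$ be a dominant rational map whose degrees grow exponentially, but which is not algebraically stable. Is the convergence $\big((f^n)^*\Theta-(f^n)^*\omega\big)/\deg f^n\to0$ still governed by Lelong numbers along finitely many subvarieties?
\end{problem}

\renewcommand\refname{References from dynamics and complex geometry}
\begin{thebibliography}{BLR}
\bibitem[BLR]{BLR} P. Bleher, M. Lyubich and R. Roeder. Lee-Yang-Fisher zeros for the DHL and 2D rational dynamics, II. Global pluripotential interpretation. arXiv:1107.5764.
\bibitem[De]{De} J.-P. Demailly. \emph{Analytic methods in algebraic geometry}. International Press, 2012.
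\bibitem[Dil]{Dil} J. Diller. Dynamics of birational maps of $\mathbb P^2$. \emph{Indiana Univ. Math. J.} 45 (1996), 721--772.
\bibitem[Di]{Di} T.-C. Dinh. Analytic multiplicative cocycles and holomorphic dynamics. \emph{Complex Var. Elliptic Equ.} 54 (2009).
\bibitem[DS]{DS} T.-C. Dinh and N. Sibony. Equidistribution towards the Green current for holomorphic maps. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008), 307--336.
\bibitem[FG]{FG} C. Favre and V. Guedj. Dynamique des applications rationnelles des espaces multiprojectifs. \emph{Indiana Univ. Math. J.} 50 (2001), 881--934.
\bibitem[FJ1]{FJ1} C. Favre and M. Jonsson. Brolin's theorem for curves in two complex dimensions. \emph{Ann. Inst. Fourier} 53 (2003), 1461--1501.
\bibitem[FJ2]{FJ2} C. Favre and M. Jonsson. Eigenvaluations. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 40 (2007), 309--349.
\bibitem[Gi]{Gi} W. Gignac. Measures and dynamics on Noetherian spaces. \emph{J. Geom. Anal.} 24 (2014).
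\bibitem[Gu]{Gu} V. Guedj. Equidistribution towards the Green current. \emph{Bull. Soc. Math. France} 131 (2003), 359--372.
\bibitem[P]{P} R. Parra. The Jacobian cocycle and equidistribution towards the Green current. arXiv:1103.4633.
\bibitem[Si]{Si} N. Sibony. Dynamique des applications rationnelles de $\mathbb P^k$. \emph{Panor. Synth\`eses} 8 (1999), 97--185.
\bibitem[Ta]{Ta} J. Taflin. Equidistribution speed towards the Green current for endomorphisms of $\mathbb P^k$. \emph{Adv. Math.} 227 (2011), 2059--2081.
\bibitem[Te]{Te} M. Temkin. Metrization of differential pluriforms on Berkovich analytic spaces. In \emph{Nonarchimedean and tropical geometry}. Springer, 2016.
\bibitem[To]{To} J.-C. Tougeron. \emph{Id\'eaux de fonctions diff\'erentiables}. Springer, 1972.
\end{thebibliography}

\renewcommand\refname{References from mathematical physics}
\begin{thebibliography}{LY}
\bibitem[F]{F} M. E. Fisher. The nature of critical points. In \emph{Lectures in Theoretical Physics}, vol. 7c. University of Colorado Press, 1965.
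\bibitem[LY]{LY} T. D. Lee and C. N. Yang. Statistical theory of equations of state and phase transitions, II. \emph{Phys. Rev.} 87 (1952), 410--419.
\end{thebibliography}

\end{document}
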